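\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{basass}[thm]{Basic Assumptions}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dcl}{\operatorname{dcl}}
\renewcommand{\epsilon}{\varepsilon}
\title[Abelian varieties without repeated factors]{Exponential-Algebraic Closedness for Abelian Varieties without Repeated Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
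\begin{document}

\begin{abstract}
We prove the \textit{Abelian Exponential-Algebraic Closedness Conjecture} of Bays and Kirby for every complex abelian variety whose simple factors are pairwise non-isogenous: each free and rotund subvariety of the tangent bundle contains a Zariski-dense set of points of the graph of the exponential. For arbitrary abelian varieties we prove the conjecture under a rotundity condition at infinity, which extends Gallinaro's theorem on products of a linear space and an algebraic variety. The proofs combine the Ax--Schanuel theorem, Rado's theorem on matroids, and point counting in o-minimal structures.
\end{abstract}

\maketitle

\section{Introduction}

A structure is \textit{quasiminimal} when each of its definable sets in one variable is countable or has countable complement. Zilber conjectured that the complex exponential field has this property. Bays and Kirby \cite{BK18} showed that it would suffice to prove \textit{Exponential-Algebraic Closedness}, an axiom from \cite{Zil05} which says that a system of polynomial and exponential equations has a solution unless there is an evident geometric obstruction. Their work also covers the exponential map $\exp:LA\to A$ of an abelian variety, where it leads to the following problem. We write $\Gamma$ for the graph of $\exp$; freeness and rotundity are recalled in Section \ref{sec:eac}.

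\begin{conj}[{\cite[Sections 8 and 9]{BK18}}]\label{conj}
Let $A$ be a complex abelian variety. Every free and rotund algebraic subvariety $V\subseteq LA\times A$ meets $\Gamma$.
\end{conj}

To our knowledge, the cases proved so far all prescribe the shape of $V$. Aslanyan, Kirby and Mantova \cite{AKM}, following Brownawell and Masser \cite{BM}, treated the varieties which project onto $LA$. Gallinaro \cite{Gal} treated the products $L\times W$ with $L$ a linear space. Aslanyan \cite{Asl} has recently proved the analogue of the conjecture for the $j$-function, extended to both half-planes.

Our main result makes no assumption on the shape of $V$.

\begin{thm*}[Theorem \ref{main}]
Let $A$ be isogenous to a product of pairwise non-isogenous simple abelian varieties, and let $V\subseteq LA\times A$ be free and rotund. Then $V\cap\Gamma$ is Zariski-dense in $V$.
\end{thm*}

This settles Conjecture \ref{conj} for all simple abelian varieties and for all products of pairwise non-isogenous elliptic curves. Our second result holds for every $A$. It contains the main theorem of \cite{Gal}, which is the case $V=L\times W$.

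\begin{thm*}[Theorem \ref{cone}]
Let $A$ be any abelian variety and $V\subseteq LA\times A$ a subvariety. Let $X$ be the projection of $V$ to $LA$, and $W$ a component of the general fibre of $V\to X$. If $X_0\times W$ is rotund for some component $X_0$ of the cone at infinity of $X$, then $V\cap\Gamma\neq\varnothing$.
\end{thm*}

We do not prove Conjecture \ref{conj} in full. When $A$ has a repeated simple factor we have only Theorem \ref{cone} and its corollary; Remark \ref{gap} locates the obstacle. In particular we do not obtain quasiminimality, for which \cite{BK18} uses all powers of $A$.

To prove Theorem \ref{main} we solve the equations a few factors at a time, keeping the partial solutions parametrized by a polydisc of infinite radius. Rado's theorem produces a set of factors on which the remaining system is infinitesimally close to one of the form $L\times W$. A solution of that limit system is then perturbed to an actual one. Passing to a limit and applying a Rouch\'e-type argument is also the plan of \cite{AKM} and \cite{Asl}. This deals with the systems that have no subsystem with as many equations as unknowns. For the others we must keep a discrete set of solutions away from the poles of the remaining equations. We do so by combining point counting with the Ax--Schanuel theorem, in the manner of Pila and Zannier \cite{PZ} and Habegger \cite{Hab}.

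Section \ref{sec:prelim} collects the analytic and o-minimal tools. Section \ref{sec:eac} discusses freeness and rotundity and proves Theorem \ref{cone}. Section \ref{sec:perfect} contains the elimination procedure, and Section \ref{sec:main} completes the proof of Theorem \ref{main}.

\section{Geometric Preliminaries}\label{sec:prelim}

\subsection{Notation and Conventions}
Varieties are complex and irreducible, and subvarieties are closed. An abelian variety $A$ has dimension $g$, Lie algebra $LA$ and period lattice $\Lambda$. Points of $LA\times A$ are written $p=(z,a)$. For an abelian subvariety $B$, we write $\pi_B$ for the quotient map on any of $LA$, $A$ and $LA\times A$. We let $\omega$ be the invariant $LA$-valued form on $A$ with $\exp^*\omega=dz$, and put $\eta=dz-\omega$. Transcendence degree is denoted by $\td$. \textit{Definable} refers to the polynomially bounded o-minimal structure $\R_{\mathrm{an}}$ or to its elementary extensions. Only restrictions of $\exp$ to bounded sets are definable.

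\subsection{Cycles and Degrees}
We parametrize effective cycles on $A$ by Chow varieties. The support $|W|$ of a cycle $W$ varies continuously, and its homology class is locally constant. If $L\leq LA$ and $\dim L+\dim W=g$, we call $W$ \textit{transversal} to $L$ if $L\oplus T_w|W|=LA$ at some smooth point $w$. As in \cite[Section 2.2]{Gal}, this means that a certain invariant semipositive form has non-zero integral over $W$. Hence it depends only on the homology class of $W$, and it is an open condition on $L$.

\begin{lem}\label{rouche}
Let $X$ be an analytic set of pure dimension $d$ near a closed ball $\overline U\subseteq\C^N$, and let $f:X\to\C^d$ be holomorphic. Suppose that $|f|>\epsilon$ on $X\cap\partial U$ and that $|f|<\epsilon$ somewhere on $X\cap U$. Then every $c$ with $|c|<\epsilon$ has a finite, non-empty preimage in $X\cap U$.
\end{lem}

\begin{proof}
Over the ball $|c|<\epsilon$ the map is proper. Its fibres are compact analytic subsets of $U$, hence finite. So its image is an analytic set of dimension $d$, which is the whole ball.
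\end{proof}

\begin{lem}\label{degree}
Let $\ell:\C^n\to LA$ be linear and injective, and let $W$ be an effective cycle transversal to $\ell(\C^n)$. Suppose given a definable family, indexed by large $R\in\R$, of holomorphic maps $t\mapsto z_R(t)\in LA$ and $t\mapsto W_{R,t}$, defined on polydiscs which exhaust $\C^n$. Suppose that $z_R(t)-z_R(0)\to\ell(t)$ and $W_{R,t}\to W$ locally uniformly as $R\to\infty$. Then, for large $R$, every point of $A$ equals $a-\exp z_R(t)$ for some $t$ and some $a\in|W_{R,t}|$.
\end{lem}

\begin{proof}
We may assume $n\geq1$ and $z_R(0)=0$. For $\rho\in\mathbb N$ let $Q=[0,\rho]^{2n}\subseteq\C^n$. Consider $\delta_R(t,a)=a-\exp z_R(t)$ on the set $\{t\in Q,\ a\in|W_{R,t}|\}$, and let $\nu_R(c)$ be the number of preimages of $c$.

The limit map $a-\exp\ell(t)$ pulls the normalized Haar form back to a form of integral $\kappa\rho^{2n}$ on $Q\times|W|$, where $\kappa>0$ is independent of $\rho$. So some point has at least $\kappa\rho^{2n}$ preimages, all isolated and interior. By Lemma \ref{rouche}, for large $R$ we have $\nu_R\geq\kappa\rho^{2n}$ on a non-empty open set.

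Join two general points of $A$ by a shortest geodesic. It misses the images of the singular and critical points, which have real codimension at least $2$. Thus $\nu_R$ changes along it only at images of points with $t\in\partial Q$, and by at most one for each such point. Now $\partial Q$ consists of $O(\rho^{2n-1})$ unit cubes. For large $R$, the restrictions of $\delta_R$ over these cubes belong to one definable family, independent of $\rho$. By o-minimality each cube contributes $O(1)$ points. Hence, if $\rho$ is large, $\nu_R>0$ on a dense set. The image of $\delta_R$ is compact, so it is $A$.
\end{proof}

\subsection{Definability and O-Minimality}\label{sec:omin}
Let $K$ be a proper elementary extension of $\R_{\mathrm{an}}$, and put $\K=K(\sqrt{-1})$. The words \textit{finite}, \textit{infinite} and \textit{infinitesimal} refer to comparison with $\R$. We use basic complex analysis for definable objects over $K$, since each instance is a first-order statement about a definable family. All radii of a polydisc are taken equal.

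\begin{lem}\label{shrink}
Let $\D\subseteq\K^n$ be a polydisc of infinite radius $\rho$.
\begin{itemize}
\item[(a)] A nowhere dense definable set misses some polydisc in $\D$ of radius $c\rho$, with $c\in\R_{>0}$.
\item[(b)] Given finitely many definable holomorphic functions on $\D$, there is a polydisc in $\D$ of radius $\sqrt\rho$ on which each of them, say $f$, either vanishes identically or has $f(x)/f(x')-1$ infinitesimal for all $x,x'$.
\end{itemize}
\end{lem}

\begin{proof}
In a definable family of nowhere dense subsets of $[0,1]^d$, each member meets $O(k^{d-1})$ of the $k^d$ cubes of side $1/k$. This gives (a). For (b), first remove the zeros of $f$ using (a). The variation of $\arg f$ along a segment is bounded uniformly in a definable family. The Borel--Carath\'eodory inequality therefore gives $|\nabla f|=O(|f|/\rho)$ on the concentric polydisc of half the radius.
\end{proof}

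In particular, after shrinking as in (b), a definable holomorphic map to a projective variety has constant standard part.

We need two particular models. The first is the field $K_0$ of germs at $+\infty$ of definable functions of a variable $R$. Each of its positive infinite elements exceeds $R^\theta$ for some real $\theta>0$. It embeds elementarily in any $K$, with $R$ going to any chosen positive infinite element.

For the second, fix a $(2^{\aleph_0})^+$-saturated nonstandard extension ${}^*\R$ and a positive infinite $R\in{}^*\R$. Call $x$ \textit{moderate} if $|x|\leq R^M$ for some $M\in\mathbb N$, and \textit{negligible} if $|x|\leq R^{-M}$ for all $M\in\mathbb N$. By polynomial boundedness and \cite[Theorem 2.12]{DL}, there is an elementary substructure $K_R\ni R$ of ${}^*\R_{\mathrm{an}}$, consisting of moderate elements, such that each moderate $x$ differs negligibly from a unique $\bar x\in K_R$. We write $\bar\Sigma$ for the set of $\bar x$ with $x\in\Sigma$ moderate, and $\Z_R$ for the image of the moderate hyperintegers.

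If $f$ is definable over $\R$ and $\bar b$ is $\dcl$-independent, then $f$ is continuous at $\bar b$. By elementarity,
\begin{equation}\label{residue}
\overline{f(b)}=f(\bar b).
\end{equation}

The next two statements are a form of the Pila--Wilkie theorem for approximations, which is due to Habegger \cite{Hab}. We prove the version that we need.

\begin{lem}\label{det}
Let $f:\R^n\times\R^l\to\R$ be definable and let $\kappa,\epsilon>0$. There are $d,M\in\mathbb N$ with the following property, for all large real $R$ and all $b\in\R^l$. The points $(x,y)\in\Z^{n+1}$ of norm at most $R^\kappa$ with $|y-f(x,b)|\leq R^{-M}$ lie on at most $R^\epsilon$ hypersurfaces. These are given by non-zero integer polynomials of degree at most $d$, with coefficients of size at most $R^M$.
\end{lem}

\begin{proof}
The case $n=0$ is clear. Otherwise put $H=2R^\kappa$, and let $D$ be the number of monomials of degree at most $d$ in $n+1$ variables. Take the part of the graph of $f(\cdot,b)$ in $[-H,H]^{n+1}$ and rescale it by $1/H$. By \cite[Corollary 5.2]{PW}, it is covered by the images of $O(1)$ maps on $(0,1)^n$ of $C^D$-norm at most $1$. Cut their domains into cubes of side $h=R^{-\epsilon/2n}$.

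For $D$ points of the graph coming from one cube, Taylor expansion bounds the determinant of the monomials by $O(H^{dD}h^{B})$, with $B\gg_n D^{1+1/n}$; this is the Bombieri--Pila estimate \cite[Section 6]{PW}. As $B/dD\to\infty$ with $d$, the determinant is less than $1/2$ for suitable $d$. For large $M$, moving the points by $R^{-M}$ changes it by less than $1/2$. So the determinant vanishes for integer points near that piece of the graph. These points therefore lie on one hypersurface, whose coefficients are minors of size $O(H^{dD})$.
\end{proof}

\begin{prop}\label{count}
Let $R$ be infinite and $\epsilon\in\R_{>0}$. There is an internal set $\Sigma\subseteq{}^*\R$ with at most $R^\epsilon$ elements and the following property. For every tuple $\lambda$ from $\Z_R$ there is an elementary substructure $K_1\subseteq\bar\Sigma$ of $K_R$ over which the $\dcl$-dimension of $\lambda$ equals its transcendence degree.
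\end{prop}

\begin{proof}
Fix the length $N$ of $\lambda$. We construct collections $\mathcal E_0,\dots,\mathcal E_N$, each of at most $2^{\aleph_0}$ internal sets of tuples of moderate hyperintegers. The only member of $\mathcal E_0$ consists of the empty tuple. For each $E\in\mathcal E_j$, each $f$ definable over $\R$ and each $\kappa\in\mathbb N$, put into $\mathcal E_{j+1}$ the set of pairs $(b,P)$, where $b\in E$ and $P$ is the coefficient vector of one of the polynomials which Lemma \ref{det} provides for $f,\kappa,\epsilon/2N$ and $b$. All these sets have at most $R^{\epsilon/2}$ elements. By saturation, one internal set $\Sigma$ with at most $R^\epsilon$ elements contains their images under all functions definable over $\R$, for all $N$. By \eqref{residue}, applied to a subtuple of $b$, we have $\dcl(\bar b)\subseteq\bar\Sigma$ whenever $b\in E\in\mathcal E_j$.

Given $\lambda$, start from the empty tuple $b$. Suppose that $K_1=\dcl(\bar b)$ is not as required. Choose a $\dcl$-basis $\bar x$ over $K_1$ among the coordinates of $\lambda$. Some further coordinate $\bar y$ is then transcendental over $K_1(\bar x)$. Here $x$ and $y$ denote the hyperintegers with these residues. We have $\bar y=f(\bar x,\bar b')$, where $b'$ is a subtuple of $b$ with $\bar b'$ independent. By \eqref{residue}, $y-f(x,b')$ is negligible. Hence $P(x,y)=0$ for some $(b,P)$ lying in a member of the next collection. Replacing $b$ by $(b,P)$ lowers $\td(\lambda/K_1)$, so we stop after at most $N$ steps.
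\end{proof}

\section{Abelian Exponential-Algebraic Closedness}\label{sec:eac}

\subsection{The Conjecture}
The hypotheses of Conjecture \ref{conj} are the first two of the following conditions.

\begin{defn}
Let $V\subseteq LA\times A$ be a subvariety.
\begin{itemize}
\item[1.] $V$ is \textit{free} if, for every abelian subvariety $B\neq A$, neither $\pi_B(z)$ nor $\pi_B(a)$ is constant on $V$.
\item[2.] $V$ is \textit{rotund} if $\dim\pi_B(V)\geq\dim A/B$ for every abelian subvariety $B$.
\item[3.] $V$ is \textit{perfectly rotund} if $\dim V=g$ and $\dim\pi_B(V)>\dim A/B$ whenever $0\neq B\neq A$.
\end{itemize}
\end{defn}

\subsection{Consequences of Freeness and Rotundity}
We use Ax's theorem \cite{Ax} in the following form.

\begin{thm}\label{ax}
Let $F\supseteq\C$ be a field with a set of derivations over $\C$, and let $C$ be the field of constants. Let $(z,a)\in LA(F)\times A(F)$ satisfy $\partial z=\omega(\partial a)$ for each derivation $\partial$, and let $B$ be the smallest abelian subvariety for which $\pi_B(a)$ is constant. For every finitely generated extension $F'\subseteq F$ of $C(z,a)$,
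$$\td(F'/C)\geq\dim B+\rk F',$$
where $\rk F'$ is the dimension of the $F$-span of the derivations restricted to $F'$.
\end{thm}

For $F'=C(z,a)$ this is \cite[Theorem 3.8]{K09}, applied in $B$. Enlarging $F'$ increases the rank by no more than the transcendence degree. Note that $\pi_B(z)$ is constant exactly when $\pi_B(a)$ is.

Part (a) of the next lemma is well known; compare \cite{K19} and \cite[Section 3.2]{Gal}.

\begin{lem}\label{rank}
\begin{itemize}
\item[(a)] If $V$ is rotund, then $\eta$ has rank $g$ at the generic point of $V$.
\item[(b)] If $V$ is perfectly rotund and $0\neq B\subseteq B'\neq A$, then $d\pi_{B'}(z)$ does not vanish on the kernel of $\pi_B(\eta)$ at the generic point of $V$.
\end{itemize}
\end{lem}

\begin{proof}
Take the derivations of $\C(V)$ annihilated by $\pi_B(\eta)$, and let $e$ be the dimension of the space they form. Let $B''\supseteq B$ be smallest such that $\pi_{B''}(a)$ is constant for them. Theorem \ref{ax}, applied in $A/B$, gives
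$$\dim V-\dim\pi_{B''}(V)\geq\dim B''/B+e.$$
For $B=0$, rotundity yields $e\leq\dim V-g$, which is (a). In (b) we then have $e=\dim B$, so $\dim\pi_{B''}(V)\leq\dim A/B''$. This forces $B''=A$.
\end{proof}

When $W$ lies in no coset of a proper abelian subvariety, the next proposition is due to Gallinaro \cite[Section 4]{Gal}. We need it without that assumption. The passage from $U$ to $U+\sqrt{-1}\,U$ in the proof is taken from his argument.

\begin{prop}\label{linear}
Let $L\leq LA$ lie in the Lie algebra of no proper abelian subvariety, and let $W\subseteq A$ be a subvariety transversal to $L$. Then $W\cap(c+\exp L)$ is Zariski-dense in $W$ for every $c\in A$.
\end{prop}

\begin{proof}
We may take $c=0$. Let $H\subsetneq W$ be Zariski-closed and contain the points where $W$ is singular or $L+T_wW\neq LA$. Suppose that $W\cap\exp L\subseteq H$. Write the Euclidean closure of $\exp L$ as $\exp U$, where $U\supseteq L$ is a real subspace, and put $L_1=U+\sqrt{-1}\,U$.

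The set $(W\setminus H)+\exp L$ is open and misses $\exp L$, so it misses $\exp U$. Lemma \ref{degree}, for the constant family, gives $W+\exp L=A$. Hence the image of $\exp^{-1}(H)\cap L_1$ in $L_1/L$ contains $U/L$. A complex submanifold of positive codimension in $L_1/L$ meets $U/L$ in a nowhere dense set. By Baire's theorem, some connected complex manifold $Y\subseteq\exp^{-1}(H)\cap L_1$ maps submersively to $L_1/L$.

Let $B$ be smallest such that $\exp Y$ lies in a coset of $B$. Then $L_1\subseteq L+LB$. So $\exp L$ and $\exp U$ have the same image in $A/B$, which is therefore an abelian subvariety. The hypothesis on $L$ gives $L+LB=LA$. Now $Y$ lies in a translate of $L_1\cap LB$, a space of dimension $\dim L_1+\dim B-g$. Theorem \ref{ax}, applied to meromorphic functions on $Y$, gives
$$\dim H+\dim L_1+\dim B-g\geq\dim B+\dim Y\geq\dim B+\dim L_1-\dim L.$$
Thus $\dim H\geq\dim W$, a contradiction.
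\end{proof}

\subsection{Rotundity at Infinity}
The \textit{cone at infinity} of a variety $X\subseteq LA$ is the limit of $X/R$ as $R\to\infty$. It is an algebraic cone of pure dimension $\dim X$.

\begin{thm}\label{cone}
Let $A$ be any abelian variety and $V\subseteq LA\times A$ a subvariety. Let $X$ be its projection to $LA$, and $W$ a component of the general fibre of $V\to X$. Suppose that $X_0\times W$ is rotund for some component $X_0$ of the cone at infinity of $X$. Then the projection of $V\cap\Gamma$ is Zariski-dense in $X$.
\end{thm}

\begin{proof}
For very general $c\in X_0$ we have $\dim\pi_B(T_cX_0)=\dim\pi_B(X_0)$ for all $B$, so $T_cX_0\times W$ is rotund. By Lemma \ref{rank}(a), $T_cX_0$ contains a subspace to which $W$ is transversal. The same then holds at all points near $c$. Choose a linear map $\phi:LA\to\C^{\dim X}$ which is bijective on $T_cX_0$. Near $c$, and for large $R$, it makes $X/R$ a finite cover of a fixed neighbourhood of $\phi(c)$.

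We work over $K_0$. Fix a dense open $X^\circ\subseteq X$ over which the fibres of $V$ form a family of cycles. By Lemma \ref{shrink}(a) and rescaling, $\phi$ has a definable holomorphic section $z(x)\in X^\circ$ over a polydisc of radius comparable to $R$, such that $z/R$ is infinitesimally close to a piece of $X_0$ near $c$. Shrink the polydisc by Lemma \ref{shrink}(b). Now the fibre of $V$ over $z(x)$ has constant standard part $W_\infty$, and the derivative of $z$ is infinitesimally close to a linear isomorphism $\ell$ onto a tangent space of $X_0$.

The cycle $W_\infty$ is homologous to the general fibre, so it is transversal to a subspace $L$ of the image of $\ell$. Restrict $x$ to the translate of $\ell^{-1}(L)$ through the centre, and read the elements of $K_0$ as functions of $R$. Lemma \ref{degree} then gives a point of $V\cap\Gamma$ over $X^\circ$.
\end{proof}

The theorem covers the rotund products $X\times W$ in which $X$ is any cone, and the case $X=LA$. It also covers every $V$ of dimension at least $g$ whose general fibre is \textit{non-degenerate}, that is, satisfies $\dim\pi_B(W)=\min(\dim W,\dim A/B)$ for all $B$. We deduce the abelian counterpart of a theorem of Mantova and Masser \cite{MM}.

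\begin{cor}
Conjecture \ref{conj} holds, for every $A$, when $V$ projects to a curve in $LA$. In particular it holds for all abelian surfaces.
\end{cor}

\begin{proof}
We may assume that $W$ is a divisor, since otherwise $W=A$. Its connected stabilizer $B$ depends only on its class, so $V$ is invariant under translation of $a$ by $B$. By freeness, the closure of $\pi_B(V)$ lies over a curve. Its general fibre consists of ample divisors, which are non-degenerate. Theorem \ref{cone} gives $(z,a)\in V$ with $a-\exp z\in B$, and then $(z,\exp z)\in V$. If $A$ is a surface, freeness leaves only the further case $X=LA$.
\end{proof}

\section{Abelian E.A.C. for Perfectly Rotund Varieties}\label{sec:perfect}

From now on $A=A_1\times\dots\times A_r$, where the $A_i$ are simple and pairwise non-isogenous, of dimensions $g_i$. For $S\subseteq[r]=\{1,\dots,r\}$ put $A_S=\prod_{i\in S}A_i$. These are the only abelian subvarieties of $A$. We write $\pr_S$ for the projection to the factors in $S$, $p_S=(z_S,a_S)$ for $\pr_S(p)$, and $V_S$ for the closure of $\pr_S(V)$. For numbers such as $g_i$, a subscript $S$ denotes the sum over $S$. Thus $V$ is free if and only if no $z_i$ or $a_i$ is constant on it, and rotund if and only if $\dim V_S\geq g_S$ for all $S$.

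Over $K=K_R$, put $\Lambda_R=\Lambda\otimes\Z_R$. An \textit{exponential point} is a point $(\lambda+u,\exp u)$ with $\lambda\in\Lambda_R$ and $u$ finite. Every point of $LA(\K)$ is at finite distance from $\Lambda_R$.

\begin{basass}\label{basic}
Throughout this section:
\begin{itemize}
\item[(1)] $V\subseteq LA\times A$ is free and perfectly rotund;
\item[(2)] linear coordinates $z_e$ are fixed on each $LA_i$;
\item[(3)] $\mathcal E_i$ is the disjoint union of the set of coordinates on $LA_i$ and the subfield $\C(a_i)$ of $\C(V)$, and the $\mathcal E_i$ are regarded as disjoint.
\end{itemize}
\end{basass}

We shall use \textit{Rado's theorem} \cite{Rad}: if subsets $\mathcal E_i$ of a matroid and integers $d_i\geq0$ satisfy $\rk\bigcup_{i\in T}\mathcal E_i\geq d_T$ for all $T$, then some independent set consists of $d_i$ elements from each $\mathcal E_i$.

The following definition records a family of solutions to the equations indexed by a set $Z$.

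\begin{defn}
A \textit{box} over $K$ consists of:
\begin{itemize}
\item a set $Z\subsetneq[r]$;
\item a relatively algebraically closed subfield $F=\C(Y)$ of $\C(V)$, with $Y$ a smooth variety;
\item a set $I$ of coordinates, $k_i$ of them on $LA_i$ for each $i\notin Z$;
\item a definable holomorphic map $\sigma:\D\to Y(\K)$, where $\D\subseteq\K^I$ is a polydisc of infinite radius.
\end{itemize}
Putting $m_i=g_i-k_i$, we require:
\begin{itemize}
\item[(B1)] $\dim Y=g_Z+|I|$, the maps $p_Z$ and $z_I$ are regular on $Y$, and $z_I\circ\sigma$ is the identity;
\item[(B2)] $\C(V)$ has a transcendence basis over $F$ consisting of $m_i$ elements of $\C(a_i)$ for each $i\notin Z$;
\item[(B3)] for some fixed $\lambda\in\pr_Z(\Lambda_R)$, along $\sigma$ the vector $z_Z-\lambda$ is finite and $a_Z=\exp(z_Z-\lambda)$;
\item[(B4)] $\sigma(\D)$ is Zariski-dense in $Y$ over $\K$.
\end{itemize}
\end{defn}

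If $Z=\varnothing$ then (B3) is empty, and we allow any $K$; otherwise $K=K_R$. Another box, or a point of $V(\K)$, \textit{lies over} this box if it maps into $\sigma(\D)$. We regard functions on $Y$ as functions on $\D$.

Restricting $\sigma$ to a smaller polydisc of infinite radius gives a box. By (B4) and Lemma \ref{shrink}(a), at the cost of a real factor in the radius we may replace $Y$ by any dense open subset. At the same cost, a map with Zariski-dense image lifts along any generically finite dominant map, because finite \'etale covers of a polydisc are trivial. We use both operations freely.

Boxes with $Z=\varnothing$ exist. By rotundity and Rado's theorem, $\C(V)$ has a transcendence basis with $g_i$ elements in each $\mathcal E_i$. Let $I$ be the set of coordinates in it, and let $F$ be the relative algebraic closure of $\C(z_I)$. Then lift any polydisc of infinite radius to $Y$.

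\begin{defn}
Let $\varnothing\neq S\subseteq[r]\setminus Z$. Let $I_S$ be the part of $I$ belonging to $S$, and write points of $\D$ as $(t,s)$ with $t\in\K^{I_S}$. The box is \textit{flat on $S$} if:
\begin{itemize}
\item[(F1)] $z_S$ is regular on $Y$, and $\td(F(a_S)/F)=m_S$;
\item[(F2)] for some linear $\ell:\C^{I_S}\to LA_S$, the vector $z_S(t,s)-z_S(t',s')-\ell(t-t')$ is infinitesimal for all $(t,s),(t',s')\in\D$;
\item[(F3)] either $|S|=1$ and $\ell=0$, or $\pr_i\circ\ell\neq0$ for all $i\in S$.
\end{itemize}
\end{defn}

Note that $\ell$ is a section of the projection $z_{I_S}$.

\begin{lem}\label{flatten}
Over every box lies a box, with the same $Z$, which is flat on some $S$.
\end{lem}

\begin{proof}
Shrink the box so that every coordinate $z_e\in F$ is regular on $Y$, and Lemma \ref{shrink}(b) holds for all the partial derivatives of these coordinates on $\D$. Let $v_e\in\K^I$ be the gradient of such a $z_e$ at the centre. Call a coordinate $z_e$ \textit{steep} if $z_e\notin F$, or if $z_e\in F$ and $v_e$ is infinite.

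We define a matroid on $\bigcup_{i\notin Z}\mathcal E_i$ as a direct sum of two parts. The first consists of the fields $\C(a_i)$ and the coordinates $z_e\notin F$, with algebraic independence over $F$. The second consists of the coordinates $z_e\in F$. Such a coordinate is a loop if $v_e$ is infinitesimal, and otherwise it is represented by the standard part of $v_e/|v_e|$ in $\C^I$. The set $I$, together with the functions in (B2), is a basis $\mathcal B$ having $g_i$ elements in each $\mathcal E_i$.

Write $\rk T$ for the rank of $\bigcup_{i\in T}\mathcal E_i$. Then $\rk T\geq g_T$, with equality for $T=[r]\setminus Z$. Let $S$ be a minimal non-empty set with $\rk S=g_S$. The elements of $\mathcal B$ belonging to $S$ span $\bigcup_{i\in S}\mathcal E_i$.

\textit{Suppose that no coordinate belonging to $S$ is steep.} The spanning property gives (F1). It also shows that the derivatives of $z_S$ with respect to $s$ are infinitesimal. The derivative with respect to $t$ is finite, with a constant standard part $\ell$. So (F2) holds on a small enough polydisc of infinite radius. If $\pr_i\circ\ell=0$, then all coordinates on $LA_i$ are loops. In that case $\rk\{i\}\leq g_i$, and $S=\{i\}$ by minimality. This is (F3).

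\textit{Suppose that a coordinate $z_{e_0}$ on $LA_{i_0}$ is steep, with $i_0\in S$.} Contract this element, and lower the demand $g_{i_0}$ by one. Every rank drops by at most one, and every non-empty $T\subseteq S\setminus\{i_0\}$ had $\rk T>g_T$. So Rado's theorem gives an independent set containing $z_{e_0}$, with $g_i$ elements in $\mathcal E_i$ for each $i\in S$. Substitute it for the part of $\mathcal B$ belonging to $S$. The result is another basis. Let $I'=I_1\cup I_2$ be its set of coordinates, where those in $I_1$ lie in $F$ and those in $I_2$ do not. Then $|I_1|=|I|$.

The derivative of $(z_e/|v_e|)_{e\in I_1}$ on $\D$ is infinitesimally close to an invertible complex matrix, and no $|v_e|$ with $e\in I_1$ is infinitesimal. Hence $z_{I_1}$ is injective on $\D$, and its image contains a polydisc of infinite radius. Let $F'$ be the relative algebraic closure of $F(z_{I_2})$. Reparametrize $\sigma$ by $z_{I_1}$, let $z_{I_2}$ range over a polydisc of the same infinite radius, and lift from $Y\times\mathbb A^{I_2}$ to a model of $F'$. This is a box with data $Z,F',I'$, lying over the given one.

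If $I_2\neq\varnothing$, then $|I'|>|I|$. Otherwise $F'=F$, and the Jacobian determinant of $z_{I'}$ with respect to $z_I$ is infinite, since $v_{e_0}$ is. By the chain rule, no set $I$ can recur when we repeat the construction. So we eventually reach the first case.
\end{proof}

\begin{lem}\label{eliminate}
Consider a box over $K_R$, of radius $\rho$, which is flat on $S$. Put $Z'=Z\cup S$.
\begin{itemize}
\item[(a)] If $Z'\neq[r]$, then over it lies a box with set $Z'$ and radius at least $\rho^{1/3}$.
\item[(b)] If $Z'=[r]$ and $H\subsetneq V$ is Zariski-closed, then over it lies an exponential point of $V\setminus H$.
\end{itemize}
\end{lem}

\begin{proof}
Let $F'=\C(Y')$ be the relative algebraic closure of $F(a_S)$, and put $I'=I\setminus I_S$. Then $\dim Y'=g_{Z'}+|I'|$, and (B2) holds for $F'$. Let $\mathcal W\subseteq Y\times A_S$ be the subvariety with function field $F(a_S)$.

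We first note a criterion for (B4). Suppose that a map from a polydisc in $\K^{I'}$ to $\mathcal W$ or $Y'$ is a section of $z_{I'}$ and satisfies (B3) for $Z'$. If no $z_j$ with $j\in Z'$ is constant along it, then its image is Zariski-dense. Indeed, apply Theorem \ref{ax} in $A_{Z'}$ to the field of definable meromorphic functions on the polydisc. It shows that the closure of the image has dimension at least $g_{Z'}+|I'|$.

\textit{Suppose that $S=\{i\}$ and $\ell=0$.} Then $I'=I$ and $\mathcal W=Y\times A_i$. By (F2), $z_i-\lambda$ is finite on $\D$ for some lattice point $\lambda$. By freeness and (B4), no $z_j$ with $j\in Z'$ is constant on $\D$. In particular $I\neq\varnothing$, so $Z'\neq[r]$. The map $(\sigma,\exp(z_i-\lambda))$ has Zariski-dense image by the criterion. Lifting it to $Y'$ proves (a).

\textit{Suppose now that $L=\ell(\C^{I_S})$ projects non-trivially to every $LA_i$ with $i\in S$.} We begin by shrinking $Y'$. In case (b), we take $Y'$ open in $V\setminus H$. In case (a), Lemma \ref{rank} lets us assume that, at each point of $Y'$, the kernel of $\pr_{Z'}(\eta)$ has dimension $|I'|$ and no $dz_j$ with $j\in Z'$ vanishes on it. We may also assume that $Y'$ is finite \'etale over $\mathcal W\setminus\mathcal H$, for some closed $\mathcal H\subsetneq\mathcal W$.

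After shrinking $Y$, the fibres of $\mathcal W$ form a family of $m_S$-cycles $W_y$, and the fibres of $\mathcal H$ lie in a family of $(m_S-1)$-cycles $H_y$, empty if $m_S=0$. Shrink $\D$ by Lemma \ref{shrink}(b), so that $W_{\sigma(x)}$ and $H_{\sigma(x)}$ have standard parts $W_\infty$ and $H_\infty$ independent of $x$.

Let $h_i$ be the pullback of an invariant K\"ahler form on $A_i$. By (B2), the semipositive form $\bigwedge_{i\in S}h_i^{m_i}$ has positive integral over $W_y$. So it has positive integral over some component $W_1$ of $W_\infty$. Hence $\dim\pr_T(W_1)\geq m_T$ for all $T\subseteq S$. Also $\dim\pr_T(L)\geq k_T$, because $\ell$ is a section of $z_{I_S}$. Every quotient of $A_S$ by an abelian subvariety is some $A_T$, so $L\times W_1$ is rotund, of dimension $g_S$. By Lemma \ref{rank}(a), $W_1$ is transversal to $L$.

Let $(t_0,s_0)$ be the centre of $\D$. Choose a lattice point $\lambda$ such that $z_S(t_0,s_0)-\lambda$ is finite, and let $c$ be its standard part. By Proposition \ref{linear}, there is $t_1\in\C^{I_S}$ such that $w=\exp(c+\ell(t_1))$ is a smooth point of $|W_\infty|$, lies outside $|H_\infty|$, and satisfies $L\oplus T_w|W_\infty|=LA_S$.

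Choose a small standard coordinate ball $U$ around $(t_1,w)$ in $\C^{I_S}\times A_S$. We require that its closure avoids $\C^{I_S}\times|H_\infty|$, and contains no other zero of $a-\exp(c+\ell(t))$ with $a\in|W_\infty|$. For each $s$, consider
$$X_s=\{(t,a):a\in|W_{\sigma(t_0+t,s)}|\},\qquad f_s(t,a)=a-\exp\big(z_S(t_0+t,s)-\lambda\big).$$
Near $\overline U$, the set $X_s$ has pure dimension $g_S$ and is infinitesimally close to $\C^{I_S}\times|W_\infty|$. By (F2), $f_s$ is infinitesimally close to $a-\exp(c+\ell(t))$. So Lemma \ref{rouche} shows that $f_s$ has a finite, non-empty set of zeros on $X_s\cap U$, and none on the boundary.

As $s$ varies, these zeros form a finite branched cover of the polydisc of the variable $s$. By Lemma \ref{shrink}(a), it has a definable holomorphic section over a polydisc of comparable radius. This gives a map to $\mathcal W\setminus\mathcal H$, which we lift to a map $\sigma'$ to $Y'$. It satisfies (B1) and (B3) for $Z'$.

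In case (b), $I'=\varnothing$ and $\sigma'$ is the required point. In case (a), the tangent spaces to $\sigma'$ are the kernels of $\pr_{Z'}(\eta)$, by dimension. So no $z_j$ with $j\in Z'$ is constant along $\sigma'$, and the criterion gives (B4). The radius is at least a real multiple of $\sqrt\rho$.
\end{proof}

Alternating the two lemmas, we find an exponential point of $V\setminus H$ over any box. For Section \ref{sec:main} we need to know in addition that these points do not cluster.

\begin{defn}
Let $\Sigma\subseteq{}^*\R$ be internal. A point of $A_S(\K)$ is \textit{$\Sigma$-special} if it is defined over $K_1(\sqrt{-1})$ for some elementary substructure $K_1\subseteq\bar\Sigma$ of $K_R$.
\end{defn}

\begin{prop}\label{perfect}
Under the Basic Assumptions \ref{basic}, there are an infinite $R$ and a real $\epsilon>0$ with the following property. For every internal $\Sigma$ with at most $R^\epsilon$ elements, and every Zariski-closed $H\subsetneq V$, there is an exponential point $(z,a)$ of $V\setminus H$ over $K_R$ such that $a$ is not $\Sigma$-special.
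\end{prop}

\begin{proof}
Over $K_0$, take a box with $Z=\varnothing$ which is flat on some $S$. For some real $\theta>0$, its radius is at least $R^\theta$ and the error in (F2) is at most $R^{-\theta}$. For any infinite $R$ it gives a flat box over $K_R$, with the same $\theta$ and $\ell$. Below we also view definable objects over $K_R$ inside ${}^*\R$, where we can count.

\textit{Case 1: $S\neq[r]$ or $m_S=0$.} Take any infinite $R$. If $S\neq[r]$, apply Lemma \ref{eliminate}(a). Either way we have a box of radius at least $R^{\theta/3}$ whose field contains $\C(a_S)$. By freeness, this field contains a non-constant ratio $f$ of projective coordinates of some $a_i$. We may assume that the denominator does not vanish on $Y$. By (B4), $f$ is not constant on $\D$.

Put $\tau=R^{\theta/35}$. On a polydisc of radius $\tau^5$, the partial derivatives of $f$ satisfy Lemma \ref{shrink}(b). Let $v\neq0$ be the largest of them at the centre $x_0$, and let $e$ be the corresponding unit vector. Consider the polydiscs of radius $\tau$ centred at $x_0+j\tau^2e$, for hyperintegers $1\leq j\leq\tau^2$. Their images under $f$ are at mutual distance at least $|v|$.

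If $\epsilon<\theta/35$, one of these images is at distance at least $|v|/3$ from $\Sigma+\sqrt{-1}\,\Sigma$. Halve the radius of that polydisc and move its centre negligibly, to obtain a box over $K_R$. For any exponential point of $V\setminus H$ over this box, $f(a)\notin\bar\Sigma+\sqrt{-1}\,\bar\Sigma$. So $a$ is not $\Sigma$-special.

\textit{Case 2: $S=[r]$ and $m_S>0$.} Now $L=\ell(\C^I)$ is a proper subspace of $LA$, of dimension $n\geq1$, which projects non-trivially to each factor. So it is not the real span of a set of lattice vectors. Let $\Lambda(Q)$ be the set of lattice vectors of norm at most $Q$ and at distance at most $Q^{-2n-1}$ from $L$.

\textbf{Claim}: For arbitrarily large $Q$, the real span of $\Lambda(Q)$ has dimension less than $2n$.

\textbf{Proof of Claim}: Suppose not. For $Q\leq Q'\leq2Q$, any $2n+1$ vectors of $\Lambda(Q)\cup\Lambda(Q')$ span a parallelepiped of volume $O(1/Q)$. For large $Q$ they are therefore dependent. So the span of $\Lambda(Q)$ is eventually a fixed space $P$ of dimension $2n$. A unit vector of $P$ has coefficients $O(Q^{2n-1})$ in a basis taken from $\Lambda(Q)$, so it is within $O(Q^{-2})$ of $L$. Hence $P=L$, which is impossible. This proves the claim.

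Take an infinite $Q$ as in the claim, and put $R=Q^{(2n+2)/\theta}$ and $\tau=Q^{1/10n}$. Consider the grid of spacing $\tau^2$ within distance $Q/\tau$ of the centre $x_0$ of $\D$. It has $\gg Q^{2n-3/5}$ points. By Lemma \ref{eliminate}(b), there is an exponential point of $V\setminus H$ over the polydisc of radius $\tau$ about the residue of each grid point.

Suppose that $a$ is $\Sigma$-special for all these points. Then each such $a$ has a finite logarithm with real coordinates in $\bar\Sigma$. So for each grid point there are $x$ within $2\tau$ of it, $u\in\Sigma^{2g}$ and $\lambda\in{}^*\Lambda$ such that
$$|z(x_0)+\ell(x-x_0)-u-\lambda|\leq2R^{-\theta}.$$
This condition is internal. If $\epsilon$ is small enough, a single $u$ serves for at least $Q^{2n-7/10}$ grid points. The corresponding $\lambda$ are distinct, and their differences lie in $\Lambda(Q)$. But by the claim $\Lambda(Q)$ has $O(Q^{2n-1})$ elements, a contradiction.
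\end{proof}

\section{Abelian E.A.C. without Repeated Factors}\label{sec:main}

We can now treat all free and rotund varieties.

\begin{thm}\label{main}
Let $A$ be isogenous to a product of pairwise non-isogenous simple abelian varieties, and let $V\subseteq LA\times A$ be free and rotund. Then $V\cap\Gamma$ is Zariski-dense in $V$.
\end{thm}

The remaining ingredient bounds the transcendence degree of an exponential point from below. We keep the notation of Section \ref{sec:perfect}.

\begin{prop}\label{schanuel}
Let $\Sigma$ be as in Proposition \ref{count}, and let $p=(z,a)$ be an exponential point of $LA_S\times A_S$ over $K_R$. There is $T\subseteq S$ such that $a_T$ is $\Sigma$-special and
$$\td(\C(p)/\C(p_T))\geq g_S-g_T.$$
\end{prop}

\begin{proof}
Write $z=\lambda+u$ with $a=\exp u$, and identify $\lambda$ with its tuple of lattice coordinates in $\Z_R$. Take $K_1$ from Proposition \ref{count}, and put $C=K_1(\sqrt{-1})$. Extend a $\dcl$-basis of $\lambda$ over $K_1$ to a $\dcl$-basis $x$ of $K_2=\dcl(K_1,\lambda,u)$ over $K_1$.

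Each element of $K_2$ is $f(x)$ for a $K_1$-definable function $f$ which is smooth near $x$. Partial differentiation of $f$ defines derivations of $K_2(\sqrt{-1})$. They have constant field $C$ and obey the chain rule, so $\partial u=\omega(\partial a)$. By the choice of $K_1$, their rank on $C(\lambda)$ is $\td(C(\lambda)/C)$.

Let $T$ be the set of $i$ for which $a_i$ is constant. Then $a_T$ is $\Sigma$-special. Theorem \ref{ax}, applied to $(u,a)$ and the field $C(\lambda,p)$, gives $\td(C(\lambda,p)/C(\lambda))\geq g_S-g_T$. Since $u_T$ is constant too, $p_T$ is defined over $C(\lambda)$, and the inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Pulling back by an isogeny, we may assume that $A=\prod_{i=1}^rA_i$. We argue by induction on $r$. Fix a Zariski-closed $H\subsetneq V$. If $\dim V>g$, a general hyperplane section of $V$ is irreducible, free, rotund and not contained in $H$. So we may assume that $\dim V=g$.

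\textit{Step 1: reduction to a tower.} Call $S$ \textit{tight} if $\dim V_S=g_S$. By rotundity and submodularity of transcendence degree, intersections of tight sets are tight. Let $S$ be tight, with $\varnothing\neq S\neq[r]$. The components of the general fibre of $V\to V_S$ are rotund, because $\dim V_{S\cup T}-\dim V_S\geq g_T$ for $T$ disjoint from $S$. If they are also free, apply the inductive hypothesis first to $V_S$, and then to a component of the fibre over a sufficiently general point of $V_S\cap\Gamma$. This gives a point of $(V\setminus H)\cap\Gamma$.

We may therefore assume that for every such $S$ there is $i\notin S$ for which $z_i$ or $a_i$ is algebraic over $\C(V_S)$. Then $S\cup\{i\}$ is tight. Starting from a minimal non-empty tight set $S_0$, we obtain a chain of tight sets
$$S_0\subset S_1\subset\dots\subset S_l=[r],$$
each obtained from the previous one by adding such an $i$. The variety $V_{S_0}$ is free and perfectly rotund.

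Every non-empty tight set $T$ contains $S_0$. Otherwise $T\cap S_0=\varnothing$, by minimality. Let $i$ be the first element of $T$ to be added along the chain, say to $S_j$. Then $\dim V_{S_j\cup T}\geq\dim V_{S_j}+\dim V_T$, so the fields $\C(V_{S_j})$ and $\C(V_T)$ are algebraically independent. One of $z_i$ and $a_i$ is algebraic over both, hence constant. This contradicts freeness.

\textit{Step 2: a generic exponential point of $V_{S_0}$.} Take $R$ and $\epsilon$ from Proposition \ref{perfect} for $V_{S_0}$, and then take $\Sigma$ from Proposition \ref{count}. Choose a proper closed subset of $V_{S_0}$ outside which all the maps $V_{S_0}\to V_T$ have fibres of the generic dimension. Proposition \ref{perfect} gives an exponential point $p_{S_0}$ of $V_{S_0}$ outside this subset, with $a_{S_0}$ not $\Sigma$-special.

Let $T\subseteq S_0$ be given by Proposition \ref{schanuel}. Then $T\neq S_0$, and
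$$g_{S_0}-\dim V_T\geq\td(\C(p_{S_0})/\C(p_T))\geq g_{S_0}-g_T.$$
So $T$ is tight, hence empty. Thus $p_{S_0}$ is a generic point of $V_{S_0}$ over $\C$.

\textit{Step 3: climbing the tower.} Let $S=S_j$ and $S'=S_{j+1}=S\cup\{i\}$. Suppose that $p_{S_0}$ has been extended to an exponential point $p_S$ which is generic in $V_S$. We extend it to such a point of $V_{S'}$.

Suppose first that $a_i$ is algebraic over $\C(V_S)$. Choose $a_i\in A_i(\K)$ so that $(p_S,a_i)$ is generic in the corresponding projection of $V$, and write $a_i=\exp u$ with $u$ finite. It suffices to find a lattice point $\lambda$ such that $z_i=\lambda+u$ has algebraically independent coordinates over $\C(p_S,a_i)$. The standard part of $-\log|x|/\log R$ is a real valuation on $\K$, trivial on $\C$. Its value group on $\C(p_S,a_i)$ has finite rational rank. Choose positive reals $\alpha_1,\dots,\alpha_{g_i}$ which are $\mathbb Q$-linearly independent modulo this group, and periods $\lambda_1,\dots,\lambda_{g_i}$ forming a complex basis of $LA_i$. Then $\lambda=\sum_\nu\overline{\lfloor R^{\alpha_\nu}\rfloor}\,\lambda_\nu$ works.

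Suppose next that $z_i$ is algebraic over $\C(V_S)$. Choose $z_i$ so that $(p_S,z_i)$ is generic in the corresponding projection of $V$. Let $a_i$ be the point for which $p=(p_S,z_i,a_i)$ is exponential. Since $V_{S'}$ is the product of that projection with $A_i$, the point $p$ lies on $V_{S'}$. Take $T\subseteq S'$ from Proposition \ref{schanuel}. If $i\notin T$, then $\td(\C(p_T)/\C)\geq g_T$. Hence $\td(\C(p)/\C)\geq g_{S'}$, and $p$ is generic. If $i\in T$, put $T'=T\setminus\{i\}$. Then
$$g_S-g_{T'}\leq\td(\C(p)/\C(p_T))\leq g_S-\dim V_{T'}-\td(\C(p_{T'},z_i)/\C(p_{T'})).$$
So $T'$ is tight and $z_i$ is algebraic over $\C(p_{T'})$. By freeness $T'\neq\varnothing$, and so $T'\supseteq S_0$ by Step 1. But then $a_{S_0}$ is $\Sigma$-special, a contradiction.

\textit{Step 4: a complex solution.} We now have an exponential point $p=(\bar\lambda+u,\exp u)$ which is generic in $V$, where $\lambda\in{}^*\Lambda$ is moderate. In particular $p\notin H$. By Lemma \ref{rank}(a), a local branch of $z-\log a$ is an open map on $V$ near $p$. So there is a positive $\varrho\in K_R$ such that every point within $\varrho$ of $\bar\lambda$ has the form $z'-u'$, with $|u'-u|<1$ and $(z',\exp u')\in V\setminus H$. By elementarity, this statement holds in ${}^*\R$. There it applies to $\lambda$, because $\lambda-\bar\lambda$ is negligible. Hence ${}^*(V\setminus H)$ meets ${}^*\Gamma$, and by transfer $V\setminus H$ meets $\Gamma$.
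\end{proof}

\begin{rem}\label{gap}
The essential use of the hypothesis on $A$ is in Lemma \ref{eliminate}, where the inequalities for the coordinate projections imply that $L\times W_1$ is rotund. This fails for the square of an elliptic curve: take both $L$ and $W_1$ to be the diagonal. We do not know how to carry out the exchange of coordinates in Lemma \ref{flatten} while preserving the inequalities for all the further quotients of a power.
\end{rem}

\subsection{An Example}
Let $\wp_1,\wp_2,\wp_3$ be the Weierstrass functions of the lattices $\Z+\sqrt{-2}\,\Z$, $\Z+\sqrt{-5}\,\Z$ and $\Z+\sqrt{-7}\,\Z$. The three elliptic curves have complex multiplication by different fields, so they are pairwise non-isogenous. Let $A$ be their product, and write $x_i$ for the Weierstrass abscissa of $a_i$.

The equations
$$z_2=z_1^2,\qquad z_3=z_1x_1,\qquad x_2+x_3=z_1$$
define a free, perfectly rotund threefold. Its projection to $LA$ is a surface which is not linear, so neither \cite{AKM} nor \cite{Gal} applies to it. By Theorem \ref{main}, the equation
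$$\wp_2(z^2)+\wp_3(z\wp_1(z))=z$$
has solutions, and the resulting triples $(z,\wp_1(z),\wp_2(z^2))$ are Zariski-dense in $\C^3$.

The equations $x_1=z_1$, $z_2=z_1^2$ and $z_3=z_1x_2$ define instead a tower as in Step 1, with $S_0=\{1\}$. Here the theorem says that, as $z$ ranges over the fixed points of $\wp_1$, the triples
$$\big(z,\ \wp_2(z^2),\ \wp_3(z\wp_2(z^2))\big)$$
are Zariski-dense in $\C^3$. No continuous parameter remains once the first equation is solved, and it is Proposition \ref{schanuel} which keeps these triples off any given surface.

\end{document}
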